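\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\proofheading}[1]{\par\noindent{\normalfont\bfseries #1}\enspace\ignorespaces}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
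\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[Tangent subbundles with positive determinant]{Rational Connectedness and Boundedness for Tangent Subbundles with Positive Determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14M22; Secondary 14J45, 14C17, 58A30}

\begin{abstract}
Let $V$ be a subbundle of the tangent bundle of a complex projective
manifold $X$, not assumed integrable. We prove that if $\det V$ is nef
and big, then any two points of $X$ are joined by a chain of rational
curves tangent to $V$. In particular, $X$ is rationally connected and
$V$ is bracket generating at every point. We also prove that the pairs
$(X,V)$ of a given dimension with $\det V$ ample form a bounded family.
For $V=T_X$ these are the theorems of Campana, Koll\'ar--Miyaoka--Mori,
and Zhang. The volume bound comes from comparing two harmonic sums on a
weighted projective bundle of jets tangent to $V$.
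\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Campana~\cite{Cam92} and Koll\'ar, Miyaoka, and Mori~\cite{KMM92} proved
that any two points of a Fano manifold are joined by a chain of rational
curves. The latter authors deduced that Fano manifolds of a given
dimension form a bounded family. Their argument has two parts.
Bend-and-break in positive characteristic produces rational curves
transverse to a given fibration, and smoothing of combs turns the
resulting chains into irreducible curves of bounded degree.
Zhang~\cite{Zha06} and Hacon--McKernan~\cite{HM07} later proved
connectedness when $-K_X$ is only nef and big.

One may ask whether these theorems persist when the positivity is
carried by a subbundle $V\subset T_X$. Distributions with ample
determinant are called Fano distributions, and their classification
was proposed and begun by Araujo, Corr\^ea, and
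Massarenti~\cite{ACM18}. When $V$ is not integrable, neither part of the
classical argument applies. There is no quotient by $V$ in positive
characteristic, and a nodal curve tangent to $V$ need not have a
smoothing tangent to $V$. For instance, the contact structure on
$\PP^3$ has pairs of incident Legendrian lines but no smooth Legendrian
conic. We show that both theorems nevertheless hold for every subbundle.

A \emph{$V$-curve} is a nonconstant morphism $f:C\to X$ from a smooth
connected projective curve with $df(T_C)\subset f^*V$, or the image of
such a morphism.

\begin{theorem}[Connectedness]\label{thm:connected}
Let $X$ be a smooth connected complex projective variety, and let
$V\subset T_X$ be a nonzero subbundle such that $\det V$ is nef and big.
Then any two points of $X$ are joined by a chain of rational
$V$-curves. In particular, $X$ is rationally connected, and the iterated
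brackets of local sections of $V$ span $T_xX$ at every point $x\in X$.
\end{theorem}

Here a subbundle has locally free quotient. Nothing is assumed about
$K_X$, about the positivity of $T_X/V$, or about the brackets of $V$.
For an ample determinant we also obtain finiteness.

\begin{theorem}[Boundedness]\label{thm:bounded}
Let $X$ be a smooth connected complex projective variety of dimension
$n$, and let $V\subset T_X$ be a nonzero subbundle with $\det V$ ample.
Then
\[
 c_1(V)^n\leq(3n)^{n(n+1)2^n}.
\]
For each $n$, all such pairs $(X,V)$ occur among the fibers of one
smooth projective family over a base of finite type, equipped with a
subbundle of its relative tangent bundle.
\end{theorem}

The constant is far from optimal. We do not prove that two points lie on
a single irreducible rational $V$-curve, and the proof of
Theorem~\ref{thm:bounded} is arranged so as not to need this.

\subsection{The construction}
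Write $r=\rk V$, $L=\det V$, and $h_k=\sum_{q=1}^k1/q$. Fix a very ample
line bundle $A$. For a curve $f:C\to X$, not necessarily tangent to $V$,
put
\[
 a=\deg f^*A,\qquad d=\deg f^*L.
\]
We lift $f$ to the affine cone over $X$ and take the $k$-jets based
along this lift whose projections to $X$ are tangent to $V$. Their
weighted projectivization is a variety $Y\to C$ of dimension $(r+1)k$.
Each subvariety $Z$ dominating $C$ has a height $\hgt(Z)$, defined by
the tautological class. Two facts are adapted from the work of Guo and
Xie~\cite{GX26} on ordinary jets. The first is $\hgt(Y)=-dh_k$. The
second is that a curve in $Y$ of height less than $-\delta a/k$, for a
constant $\delta$, determines a surface ruled by rational $V$-curves and
containing $f(C)$.

We add two estimates for the heights of subvarieties. Let $\sigma$ be a
section of a line bundle $\cN$ with $\deg f^*\cN=-e<0$, and suppose that
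$\sigma$ vanishes to order at most $s$ along $f(C)$ when only
derivatives in the directions of $V$ are counted. Cutting $Y$ by
successive Taylor coefficients of $\sigma$ gives a subvariety with
\begin{equation}\label{eq:intro-upper}
 \hgt(Z)\leq-\Bigl(d+\frac es\Bigr)\log k+O(1).
\end{equation}
When $L$ is nef and big, this gives a ruled surface whose second section
has degree smaller than that of the first by a fixed factor. Applied to
multisections of the quotient of $X$ by chains of rational $V$-curves,
it proves Theorem~\ref{thm:connected}.

In the other direction, curves of very negative height come from
rational curves of small degree, and these form families of small
dimension. When $L$ is ample, summing the successive minima of the height
produces a second harmonic sum:
\begin{equation}\label{eq:intro-lower}
 \hgt(Z)\geq-2nd\log k+O(1)\qquad\text{for every }Z.
\end{equation}
The error terms depend on the embedding, but the coefficients of
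$\log k$ do not. We compare \eqref{eq:intro-upper} and
\eqref{eq:intro-lower} after modifying $Y$ over one point of $C$. For any
two points $x,y$ of a $V$-curve, the orders of $\sigma$ along $V$ then
satisfy
\[
 \nu_x(\sigma)\leq\deg f^*\cN+3nd\,\nu_y(\sigma).
\]
No information on the normal bundle of the curve enters. The inequality
can therefore be iterated along a chain, and it takes the place of
smoothing in the proof of Theorem~\ref{thm:bounded}.

\subsection{Related work and examples}
Under our hypotheses, Miyaoka's generic semipositivity
theorem~\cite{Miy87} shows that $X$ is uniruled. Stronger conclusions
were known in several special cases. If the bundle $V$ itself is ample,
then $X$ is a projective space, by
Andreatta--Wi\'sniewski~\cite{AW01}, after
Campana--Peternell~\cite{CPe98}. A regular foliation other than $T_X$
cannot have ample determinant, by Miyaoka~\cite{Miy93}, or nef and big
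determinant, by Druel~\cite{Dru17}; this is the integrable case of
Theorem~\ref{thm:connected}. For contact structures, $\det V$ is
proportional to $-K_X$, and classification results are given
in~\cite{KPSW00,OAI26}. The theorems of
Bogomolov--McQuillan~\cite{BM16} and Campana--P\u{a}un~\cite{CP19}
produce rational curves in the leaves of a foliation and require
positive minimal slope. To our knowledge, neither the rational
connectedness nor the boundedness of $X$ was known for an arbitrary
subbundle with ample determinant.

Jets tangent to a subbundle, and the harmonic factor in their curvature,
were studied by Demailly~\cite{Dem97,Dem11}. The intersection formula and
the passage from a jet to a ruled surface are due to
Guo--Xie~\cite{GX26} for $V=T_X$; Chen--Tseng~\cite{CT26} gave a
logarithmic version. We prove the variants that we need.
Lemma~\ref{lem:minima} is a geometric form of S.~Zhang's inequality on
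successive minima~\cite{Zha95}. Lemma~\ref{lem:contact} is an analogue,
for jets tangent to $V$, of the bound for the log canonical threshold by
the multiplicity, expressed through jets as in~\cite{Mus02}. Bounding a
volume by following multiplicities along rational curves goes back to
Nadel~\cite{Nad91}, Campana, and Koll\'ar--Miyaoka--Mori.

Besides tangent bundles and contact structures, examples arise by
taking preimages. Let $X=\PP(\OO\oplus\OO(j))$ over $\PP^{2m+1}$, with
$m\geq1$, and let $V$ be the preimage of the contact distribution. Then
$\det V$ is ample for $0\leq j<2m$, and it is nef and big for $j=2m$.
Neither nefness nor bigness alone suffices in
Theorem~\ref{thm:connected}. Take $V=T_X$, with $X$ an abelian variety or
the surface $\PP(\OO\oplus M)$ for an ample line bundle $M$ on an
elliptic curve.

Section~\ref{sec:jets} sets up the jets and their heights.
Sections~\ref{sec:contact} and~\ref{sec:realization} establish the upper
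and lower estimates. Theorem~\ref{thm:connected} is proved in
Section~\ref{sec:chains}, and Theorem~\ref{thm:bounded} in
Sections~\ref{sec:volume} and~\ref{sec:boundedness}.

\section{Directed jets and their heights}\label{sec:jets}

Throughout, $X$ is a smooth connected complex projective variety of
dimension $n$, the subbundle $V\subset T_X$ has rank $r\geq1$, and
$L=\det V$. Fix an embedding $X\subset\PP^N$ and put $A=\OO_X(1)$. Let
$\widehat X$ be the affine cone without its vertex, and let
$\widehat V\subset T_{\widehat X}$ be the preimage of $V$. It has rank
$r+1$ and is invariant under scalars.

For large $m$, the bundle $(T_X/V)^\vee(m)$ is generated by restrictions
of sections of $\Omega_{\PP^N}(m)$. We may therefore fix an integer
$\delta\geq1$ such that $X$ is defined by forms of degree at most
$\delta$, and $\widehat V$ is defined on $\widehat X$ by polynomial
one-forms whose coefficients have degree less than $\delta$.

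\subsection{Jets tangent to the subbundle}
Near any point of $X$ there are \'etale coordinates
$z_1,\ldots,z_r,w_1,\ldots,w_{n-r}$ in which $V$ has a frame
\[
 \xi_i=\frac{\partial}{\partial z_i}
       +G_i\cdot\frac{\partial}{\partial w},\qquad 1\leq i\leq r.
\]
A formal arc $\gamma(t)$ is tangent to $V$ if
$w'=\sum_iG_i(\gamma)z_i'$. Equivalently, every local function $g$
satisfies
\begin{equation}\label{eq:tangent}
 \frac{d}{dt}g(\gamma)=\sum_i z_i'\,(\xi_ig)(\gamma).
\end{equation}
A $k$-jet is tangent to $V$ if this holds modulo $t^k$. The equation can
be solved recursively for the coefficients of $w$. Hence the tangent
$k$-jets with a given center form an affine space $\mathbb A^{rk}$, with
coordinates the coefficients $z_{i,q}$ of $t^q$ in $z_i$, for
$1\leq q\leq k$. We give $z_{i,q}$ weight $q$.

For a word $I=(i_1,\ldots,i_l)$, put $|I|=l$ and
$\xi_I=\xi_{i_1}\cdots\xi_{i_l}$. Iterating \eqref{eq:tangent} shows
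that the coefficient of $t^j$ in $g(\gamma)$ is
\begin{equation}\label{eq:taylor}
 g^{[j]}=\sum_{|I|\leq j}(\xi_Ig)(\gamma(0))\,U_{I,j}.
\end{equation}
Here $U_{I,j}$ is a universal polynomial in the $z_{i,q}$, homogeneous of
weight $j$ and of ordinary degree $|I|$, and $U_{(i),j}=z_{i,j}$. The
same description applies to $\widehat V$, with one more coordinate $z_0$
in the scalar direction.

\subsection{The weighted bundle over a curve}
Let $f:C\to X$ be a nonconstant morphism from a smooth connected
projective curve, and set $a=\deg f^*A$ and $d=\deg f^*L$. The equations
of $\widehat X$ define a family of punctured cones inside
$\Tot(f^*A^{\oplus(N+1)})$, and the homogeneous coordinates of $f$ give a
section $\widehat f$ of this family. By scalar invariance, $\widehat V$
defines a subbundle of its relative tangent bundle. The restriction
$E=\widehat f^*\widehat V$ is an extension of $f^*V$ by $\OO_C$, so
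\[
 \rk E=r+1,\qquad\deg E=d.
\]

Let $J\to C$ be the scheme of $k$-jets in the fibers of this family that
are centered on $\widehat f$ and tangent to $\widehat V$. Its sheaf of
functions $\cS=\bigoplus_m\cS_m$ is graded by weight, and locally
\[
 \cS=\OO_C[z_{i,q}:0\leq i\leq r,\ 1\leq q\leq k].
\]
Let $\mathcal I=\bigoplus_{m>0}\cS_m$. By \eqref{eq:taylor}, the class of
$g^{[q]}$ modulo $\mathcal I^2$ depends only on the restriction of $dg$
to $E$. This identifies the weight-$q$ part of
$\mathcal I/\mathcal I^2$ with $E^\vee$ for $1\leq q\leq k$.

We also need a modification over one point. Let $\Delta$ be either the
zero divisor or a point $p\in C$, and put
\[
 \cS^\Delta=\sum_{l\geq0}\mathcal I^l(l\Delta)
 \subset\cS\otimes\CC(C).
\]
Thus $\cS^0=\cS$. If $u$ is a uniformizer at $p$, then near $p$ the
algebra $\cS^p$ is the polynomial algebra on the elements $z_{i,q}/u$.
Define
\[
 \pi:Y^\Delta=\Proj_C\cS^\Delta\longrightarrow C,\qquad
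 D=\dim Y^\Delta=(r+1)k.
\]
This is a projective variety, locally the product of an open subset of
$C$ and a weighted projective space. For $m$ sufficiently divisible,
$\OO(m)$ is a relatively ample line bundle. Write $H=c_1(\OO(m))/m$, and
let $F$ be the class of a fiber.

\subsection{Heights}
An integral closed subvariety of $Y^\Delta$ is \emph{dominant} if it maps
onto $C$. A dominant curve is called a \emph{multisection}.

\begin{definition}
The \emph{height} of a dominant subvariety $Z$ of dimension $\ell$ is
\[
 \hgt(Z)=\frac{H^\ell\cdot Z}{H^{\ell-1}\cdot F\cdot Z}.
\]
\end{definition}

The denominator is positive by relative ampleness. The following formula
is that of~\cite[Proposition~2.4]{GX26}; we use the filtration argument
of~\cite[\S2]{CT26}.

\begin{proposition}[The height of the jet space]\label{prop:height}
One has $\hgt(Y^\Delta)=-\bigl(d-(r+1)\deg\Delta\bigr)h_k$.
\end{proposition}

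\begin{proof}
Put $d'=\deg E(-\Delta)=d-(r+1)\deg\Delta$. Filter $\cS^\Delta$ by the
powers of its ideal of positive weight. The associated graded algebra
is the symmetric algebra on $k$ copies of $E^\vee(\Delta)$, placed in
weights $1,\ldots,k$. Therefore
\[
 R(x):=\sum_m\rk(\cS^\Delta_m)x^m=\prod_{q=1}^k(1-x^q)^{-(r+1)},
 \qquad
 \sum_m\deg(\cS^\Delta_m)x^m=-d'R(x)\sum_{q=1}^k\frac{x^q}{1-x^q}.
\]
In both series the pole at $x=1$ has larger order than any other pole.
With $v=(k!)^{-(r+1)}$, we obtain
\[
 \rk\cS^\Delta_m=\frac{v\,m^{D-1}}{(D-1)!}+O(m^{D-2}),\qquad
 \deg\cS^\Delta_m=-\frac{vd'h_k\,m^D}{D!}+O(m^{D-1}).
\]
Asymptotic Riemann--Roch on a fiber and on $Y^\Delta$ now gives
$H^{D-1}\cdot F=v$ and $H^D=-vd'h_k$.
\end{proof}

\begin{lemma}[Cutting by a section]\label{lem:cut}
Let $Z$ be dominant of dimension $\ell\geq2$. Suppose that
$\OO(m)\otimes\pi^*B$ has a nonzero section on $Z$, where $m>0$ is
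sufficiently divisible and $B$ is a line bundle on $C$. Then its zero
divisor has a dominant component $Z'$ with
\[
 \hgt(Z')\leq\hgt(Z)+\frac{\deg B}{m}.
\]
\end{lemma}

\begin{proof}
The zero divisor $G$ has class $mH+(\deg B)F$ on $Z$. Since $F^2=0$,
\[
 \frac{H^{\ell-1}\cdot G}{H^{\ell-2}\cdot F\cdot G}
 =\hgt(Z)+\frac{\deg B}{m},
\]
and the denominator is positive. A component of $G$ contained in a fiber
contributes positively to the numerator and nothing to the denominator.
Once these components are removed, the ratio is a weighted average of the
heights of the dominant components.
\end{proof}

\begin{lemma}[Successive minima]\label{lem:minima}
Let $\lambda_1,\ldots,\lambda_D$ be rational numbers. Suppose that, for
each $i$, all multisections of height less than $\lambda_i$ lie in a
closed subset of dimension less than $i$. Then every dominant $Z$
satisfies
\[
 \hgt(Z)\geq\lambda_1+\cdots+\lambda_{\dim Z}.
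\]
\end{lemma}

\begin{proof}
We use induction on $\ell=\dim Z$. For $\ell=1$ this is the hypothesis.
For $\ell\geq2$, the class $H-\lambda_\ell F$ is nonnegative on every
curve of $Z$ that is not contained in a certain proper closed subset.
By~\cite[Theorem~0.2]{BDPP13}, a line bundle on a projective manifold is
pseudoeffective if it is nonnegative on all covering families of curves.
Applied on a resolution of $Z$, this shows that $H-\lambda_\ell F$ is
pseudoeffective. Since $H+tF$ is ample for large $t$, the class
$H-\lambda F$ is big on $Z$ for each rational $\lambda<\lambda_\ell$.
Lemma~\ref{lem:cut} gives a dominant divisor $Z'\subset Z$ with
$\hgt(Z)\geq\hgt(Z')+\lambda$. Apply the induction hypothesis to $Z'$ and
let $\lambda$ tend to $\lambda_\ell$.
\end{proof}

\section{Contact with a divisor and the upper estimate}\label{sec:contact}

\subsection{The order along the subbundle}
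Let $\sigma$ be a section of a line bundle $\cN$ on $X$, represented in a
local frame by a function $g$. Let $\fa_l$ be the ideal generated by the
$\xi_Ig$ with $|I|\leq l$. By the Leibniz rule, it does not depend on the
frames of $V$ and $\cN$. Define
\[
 \nu_x(\sigma)=\nu_x(g)=\inf\{l:\fa_{l,x}=\OO_{X,x}\}
 \in\mathbb Z_{\geq0}\cup\{\infty\}.
\]
This is the nonholonomic order of sub-Riemannian geometry~\cite{Bel96}.
It is upper semicontinuous in $x$, it is zero where $\sigma$ does not
vanish, and $\nu_x(\sigma)\geq\mult_x\sigma$. The increasing sequence
$\fa_l$ stabilizes to an ideal that is stable under differentiation along
$V$. Its zero set $\Sigma(\sigma)$ is the locus where $\nu_x(\sigma)$ is
infinite, and $\nu_x(\sigma)$ is bounded on $X\setminus\Sigma(\sigma)$.

\begin{lemma}[Restriction to a tangent curve]\label{lem:restriction}
If $f:C\to X$ is a $V$-curve and $p\in C$, then
\[
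 \ord_pf^*(\xi_Ig)\geq\nu_{f(p)}(g)-|I|.
\]
In particular, a $V$-curve that meets the zero set of an ideal stable
under $V$ is contained in that zero set.
\end{lemma}

\begin{proof}
By \eqref{eq:tangent}, the $l$-th derivative of $f^*(\xi_Ig)$ is a
combination, with regular coefficients, of the functions $f^*(\xi_Kg)$
with $|K|\leq|I|+l$. These vanish at $p$ when
$|I|+l<\nu_{f(p)}(g)$. For the second assertion, each element of a stable
ideal has infinite order at every point of its zero set.
\end{proof}

\subsection{Contact loci}
The next lemma shows that high contact with $g=0$ imposes proportionally
many conditions on a tangent jet. Its constant does not depend on how
many brackets are needed to span $T_xX$. This independence is essential
for boundedness.

\begin{lemma}[The codimension of contact]\label{lem:contact}
Suppose that $\nu_x(g)\leq s$. Let $Z$ be an irreducible closed subset of
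codimension at most $\kappa$ in the space of $k$-jets tangent to $V$ and
centered at $x$. If $s(\kappa+n)\leq k$, then a general $\gamma\in Z$
satisfies
\[
 \ord_tg(\gamma)\leq s(\kappa+n).
\]
\end{lemma}

\begin{proof}
For $0\leq l\leq s$, let $o_l$ be the order of $\fa_l$ along a general jet
of $Z$, with $o_l=k+1$ if $\fa_l$ vanishes on that jet. Fix a smooth point
$\gamma\in Z$ where all these values are attained. Since $o_s=0$, it
suffices to prove
\begin{equation}\label{eq:one-step}
 o_l\leq o_{l+1}+\kappa+n.
\end{equation}
We may assume $o_{l+1}<o_l$. Then there are $\psi\in\fa_l$ and an index
$i$ such that $(\xi_i\psi)(\gamma)$ has order $o_{l+1}$. The functions
$\psi^{[j]}$ with $j<o_l$ vanish on $Z$. Hence their differentials at
$\gamma$ have rank at most $\kappa$. We bound this rank from below.

\proofheading{The linearized equation.}
Extend $\gamma$ to a formal arc tangent to $V$. Replace $z_i$ by
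$z_i+\varepsilon\phi$, where $\phi\in t\CC[[t]]$ and $\varepsilon^2=0$,
and keep the other $z$-coordinates fixed. Write the resulting variation
of $w$ as $G_i(\gamma)\phi+\eta$. In the linearization of
$w'=\sum_jG_j(\gamma)z_j'$ the terms containing $\phi'$ cancel, and one is
left with
\[
 \eta'=\Lambda\eta+\zeta\phi,\qquad\eta(0)=0.
\]
The matrix $\Lambda(t)$ and the vector $\zeta(t)$ do not depend on
$\phi$. By variation of constants, the variation of $\psi(\gamma)$ has
the form
\[
 T\phi=\alpha\phi+\beta\cdot\int_0^t\chi\phi,
 \qquad\alpha=(\xi_i\psi)(\gamma),\quad
 \beta,\chi\in\CC[[t]]^{n-r}.
\]

\proofheading{The rank.}
Denote Taylor coefficients of $\alpha,\beta,\chi$ by subscripts. Then
\[
 T(t^q)=\sum_{m\geq0}R_m(q)\,t^{q+m},\qquad
 R_m(q)=\alpha_m+\sum_{m_1+m_2=m-1}
        \frac{\beta_{m_1}\cdot\chi_{m_2}}{q+m_2+1}.
\]
Let $o$ be the least $m$ for which the rational function $R_m$ is nonzero.
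Since $R_m(\infty)=\alpha_m$, we have $o\leq o_{l+1}$. The residues of
the preceding functions vanish, so $\beta_{m_1}\cdot\chi_{m_2}=0$
whenever $m_1+m_2<o-1$. The nonzero products with $m_1+m_2=o-1$ are thus
the diagonal entries of a triangular submatrix of
$(\beta_{m_1}\cdot\chi_{m_2})$. This matrix has rank at most $n-r$.
Consequently $R_o$ has at most $n-r$ poles, all simple, and is finite at
infinity. It therefore has at most $n-r$ zeros.

For all but at most $n-r$ of the integers $q$ with $1\leq q<o_l-o$, the
series $T(t^q)$ has order exactly $q+o$. These series are linearly
independent modulo $t^{o_l}$, and each such $q$ is at most $k$. It
follows that
\[
 \kappa\geq o_l-o-1-(n-r)\geq o_l-o_{l+1}-n,
\]
which is \eqref{eq:one-step}.
\end{proof}

\subsection{A subvariety of small height}
We now cut the jet space by the Taylor coefficients of $\sigma$, one at
a time. We use the convention $h_0=0$.

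\begin{proposition}[The upper estimate]\label{prop:upper}
Let $\sigma\in H^0(X,\cN)$ vanish on $f(C)$, and let $s\geq1$ be an
integer with $\nu_x(\sigma)\leq s$ for general $x\in f(C)$. Assume one of
the following:
\begin{enumerate}
\item[(i)] $\Delta=0$ and $\tau=0$;
\item[(ii)] $f$ is a $V$-curve, $\Delta=p$, and $\tau$ is an integer with
$0\leq\tau\leq\nu_{f(p)}(\sigma)$.
\end{enumerate}
Suppose that $e:=\tau-\deg f^*\cN\geq0$ and $k\geq sn$. Then some
dominant $Z\subset Y^\Delta$ satisfies
\[
 \hgt(Z)\leq\hgt(Y^\Delta)
 -\frac es\bigl(h_{\lfloor k/s\rfloor}-h_{n-1}\bigr).
\]
\end{proposition}

\begin{proof}
\proofheading{The coefficients.}
Represent $\sigma$ locally by $g$. The coefficients $g^{[j]}$ are local
sections of $\cS_j$, and $g^{[0]}=0$. In case~(ii) we claim that
$g^{[j]}\in u^\tau\cS^p_j$ near $p$. Indeed, in \eqref{eq:taylor} the
polynomial $U_{I,j}$ lies in $u^{|I|}\cS^p_j$. Its coefficient
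$f^*(\xi_Ig)$ is regular and has order at least $\tau-|I|$ at $p$, by
Lemma~\ref{lem:restriction}. So in both cases $g^{[j]}$ is a local
section of $\cS^\Delta_j(-\tau\Delta)$.

\proofheading{The successive cuts.}
Start with $Z_0=Y^\Delta$. Suppose that a dominant $Z_\kappa$ of
codimension $\kappa$ has been constructed, with $s(\kappa+n)\leq k$. Its
dimension is at least $2k-\kappa\geq2$. Over a general $c\in C$, the cone
over $Z_\kappa$ has codimension $\kappa$ in $J_c$. Its projection to the
jets on $X$ centered at $f(c)$ has codimension at most $\kappa$. By
Lemma~\ref{lem:contact}, the least $j$ for which $g^{[j]}$ is nonzero on
$Z_\kappa$ satisfies $1\leq j\leq s(\kappa+n)$.

Multiplying $g$ by a unit multiplies $g^{[j]}$ by the value of that unit
at the center, up to multiples of the earlier coefficients. These lie in
the ideal of $Z_\kappa$. For sufficiently divisible $m$, the elements
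$(g^{[j]})^{m/j}$ therefore glue to a nonzero section on $Z_\kappa$ of
\[
 \OO(m)\otimes\pi^*\bigl(f^*\cN(-\tau\Delta)\bigr)^{\otimes m/j}.
\]
Lemma~\ref{lem:cut} gives a dominant divisor
$Z_{\kappa+1}\subset Z_\kappa$ with
\[
 \hgt(Z_{\kappa+1})\leq\hgt(Z_\kappa)-\frac ej
 \leq\hgt(Z_\kappa)-\frac{e}{s(\kappa+n)}.
\]
Summing over $0\leq\kappa\leq\lfloor k/s\rfloor-n$ proves the assertion.
\end{proof}

\section{Ruled surfaces and the lower estimate}\label{sec:realization}

A multisection of sufficiently negative height consists of jets of
rational $V$-curves. To use this on special fibers, we first check that
tangency to $V$ survives degeneration.

\begin{lemma}[Specialization]\label{lem:specialization}
Let $S\to B$ be a proper surjective morphism from a smooth connected
surface to a smooth curve, and let $\Phi:S\to X$ be a morphism whose
restriction to a general fiber is tangent to $V$. Then each component of
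each fiber is either contracted or mapped onto a $V$-curve.
\end{lemma}

\begin{proof}
Near a general point of a component, there are analytic coordinates in
which the fibration is $(x,y)\mapsto y^m$. The image of
$\partial/\partial x$ in the vector bundle $\Phi^*(T_X/V)$ vanishes on a
dense open set. Hence it also vanishes on $y=0$.
\end{proof}

The following construction is that of~\cite[\S\S3--4 and
Proposition~6.1]{GX26}, with the equations of $\widehat V$ added to those
of the cone.

\begin{proposition}[The ruled surface]\label{prop:surface}
Let $\Gamma\subset Y^\Delta$ be a multisection with
$\mu:=-\hgt(\Gamma)>\delta a/k$. There are a finite cover
$\rho:\widetilde C\to C$ by a smooth connected curve, a smooth projective
surface $S\to\widetilde C$ whose fibers are trees of rational curves, and
a morphism $\Phi:S\to X$ with the following properties.
\begin{enumerate}
\item[(i)] The restriction $b:\PP^1\to X$ of $\Phi$ to a general fiber is
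nonconstant. Every noncontracted component of a fiber maps onto a
rational $V$-curve.
\item[(ii)] There are two sections, on which $\Phi$ restricts to
$f\circ\rho$ and to a morphism $f':\widetilde C\to X$, such that every nef
line bundle $\mathcal P$ on $X$ satisfies
\[
 \frac{\deg f'^*\mathcal P}{\deg\rho}+\mu\deg b^*\mathcal P
 \leq\deg f^*\mathcal P.
\]
\item[(iii)] A general point of $\Gamma$, lying over $c\in C$, is
represented by the $k$-jet of a tuple of coprime polynomials that lifts
one of the maps $b$ and takes the value $\widehat f(c)$ at $t=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\proofheading{The parameter line.}
The generic point of $\Gamma$ lifts to a nonzero point of the weighted
cone over a finite extension $K$ of $\CC(\Gamma)$. Let
$\operatorname{ev}$ denote evaluation at this point. Enlarge $K$ so that,
in each of finitely many charts, the value of each generator of weight
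$q$ is a $q$-th power. Let $\widetilde C$ be the smooth projective curve
with function field $K$. For $y\in\widetilde C$, put
\[
 \omega_y=\min\Bigl\{\frac{\ord_y\operatorname{ev}(x)}q:
 q\geq1,\ x\in(\cS^\Delta_q)_{\rho(y)}\Bigr\}.
\]
The minimum is attained at a generator. It is thus an integer, and it is
zero for almost all $y$. With $M=\OO_{\widetilde C}(\sum_y\omega_yy)$,
evaluation is a graded homomorphism
\[
 \rho^*\cS^\Delta\longrightarrow\bigoplus_{q\geq0}M^{-q},
\]
surjective in all degrees divisible by $k!$. So $\OO(m)$ pulls back to
$M^{-m}$, and $\deg M=\mu\deg\rho>0$.

\proofheading{The polynomial map.}
The coefficient of $t^q$ in an ambient coordinate is a section of
$f^*A\otimes\cS_q$, and $\cS\subset\cS^\Delta$. It evaluates to a section
of $\rho^*f^*A\otimes M^{-q}$, which is zero for $q>a/\mu$. The
remaining coefficients define a tuple $P=(P_0,\ldots,P_N)$ on $\Tot(M)$,
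polynomial of degree at most $a/\mu<k/\delta$ on each fiber. The
equations of $\widehat X$ and $\widehat V$ pull back under $P$ to
polynomials of degree less than $k$ in the fiber coordinate. They vanish
modulo $t^k$, hence identically. Thus $P$ defines a rational map to $X$
that is tangent to $V$ on the fibers. It is regular along the zero
section, where it equals $f\circ\rho$.

\proofheading{The two sections.}
Compactify $\Tot(M)$ to a ruled surface, with zero section $C_0$,
infinity section $C_\infty$, and fiber class $F_0$. Then
\begin{equation}\label{eq:sections}
 C_0\equiv C_\infty+(\deg M)F_0.
\end{equation}
As noted in~\cite{CT26}, this shows that $C_0$ meets every integral
curve other than $C_\infty$ that dominates $\widetilde C$. The tuple $P$
has no zero on $C_0$, so its common zero locus does not dominate
$\widetilde C$. On a general fiber the $P_i$ are therefore coprime. They
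are not all constant, because the jet is nonconstant. This proves (iii)
and shows that $b$ is nonconstant.

Resolve the rational map by blowing up points away from $C_0$, and call
the result $\Phi:S\to X$. Lemma~\ref{lem:specialization} completes the
proof of (i). Let $f'$ be the restriction of $\Phi$ to the strict
transform of $C_\infty$. The total transform of $C_\infty$ exceeds the
strict transform by an effective divisor. Pulling back
\eqref{eq:sections} and intersecting with $\Phi^*\mathcal P$ gives (ii).
\end{proof}

\begin{proposition}[The lower estimate]\label{prop:lower}
If $L$ is ample, then every dominant $Z\subset Y^\Delta$ satisfies
\[
 \hgt(Z)\geq-2nd\,h_D-(r+1)\delta a.
\]
\end{proposition}

\begin{proof}
\proofheading{Counting rational curves.}
We use the following form of bend-and-break
\cite{MM86}, \cite[Proposition~3.5]{Deb01}. If a nonconstant map $b$ from
a smooth projective curve has a positive-dimensional family of
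deformations fixing its values at $m$ points, then $X$ contains a
rational curve of $L$-degree at most $2\deg b^*L/m$. Consequently a map
$b:\PP^1\to X$ of $L$-degree $\ell\geq1$ is isolated among the maps with
the same values at $2\ell+1$ points. The scheme of pairs
\[
 \mathcal H_\ell=\{(c,b)\in C\times\Hom(\PP^1,X):
 b(0)=f(c),\ \deg b^*L=\ell\}
\]
is therefore of finite type and of dimension at most $2n\ell+1$.

A pair $(c,b)$ determines a unique tuple of coprime polynomials that
lifts $b$ and takes the value $\widehat f(c)$ at $0$. The points of $J$
that are $k$-jets of these tuples form a constructible set, stable under
rescaling of $t$. Projectivize it over $C\setminus\Delta$ and take the
closure. We obtain a closed subset $W_\ell\subset Y^\Delta$ of dimension
at most $2n\ell$.

\proofheading{The second harmonic sum.}
Put $\lambda_i=-\max\{\delta a/k,\,2nd/i\}$. Let $\Gamma$ be a
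multisection of height $-\mu<\lambda_i$. By
Proposition~\ref{prop:surface}, it lies in $W_\ell$ for some
$\ell\leq d/\mu<i/(2n)$. The union of these finitely many sets has
dimension less than $i$. Lemma~\ref{lem:minima} now gives
\[
 \hgt(Z)\geq-\sum_{i=1}^D\Bigl(\frac{\delta a}{k}+\frac{2nd}{i}\Bigr)
 =-(r+1)\delta a-2nd\,h_D.\qedhere
\]
\end{proof}

\section{Rational chains through every pair of points}\label{sec:chains}

In this section $L$ is nef and big. Choose $m\geq1$ and a nonzero
section $\sigma$ of $\cN=L^m\otimes A^{-1}$. Put
$\Sigma=\Sigma(\sigma)$, and fix $s\geq1$ such that
$\nu_x(\sigma)\leq s$ for all $x\notin\Sigma$.

\begin{lemma}[Uniform shortening]\label{lem:shortening}
There is $\varepsilon>0$ such that every nonconstant $f:C\to X$ with
$f(C)\not\subset\Sigma$ admits a surface as in
Proposition~\ref{prop:surface} with
\[
 \frac{\deg f'^*A}{\deg\rho}\leq(1-\varepsilon)\deg f^*A.
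\]
\end{lemma}

\begin{proof}
Fix $k\geq sn$, independently of $f$, so that
\[
 \frac{h_k}{2m}>(r+1)\delta,\qquad
 \frac{h_{\lfloor k/s\rfloor}-h_{n-1}}{2s}>(r+1)\delta.
\]
We claim that some dominant $Z\subset Y^0$ has height less than
$-(r+1)\delta a$. If $d\geq a/(2m)$, we may take $Z=Y^0$, by
Proposition~\ref{prop:height}. Otherwise $\deg f^*\cN=md-a<-a/2$, so
$\sigma$ vanishes on $f(C)$. Nefness gives $\hgt(Y^0)\leq0$, and
Proposition~\ref{prop:upper}(i) supplies $Z$.

If every multisection had height at least $-\delta a/k$, then
Lemma~\ref{lem:minima} would give
$\hgt(Z)\geq-D\delta a/k=-(r+1)\delta a$. Hence
Proposition~\ref{prop:surface} applies to some multisection. Its
part~(ii), with $\mathcal P=A$ and $\deg b^*A\geq1$, proves the lemma
with $\varepsilon=\delta/k$.
\end{proof}

We use the quotient theorem of Campana and Koll\'ar--Miyaoka--Mori in
the form of~\cite[Theorem~IV.4.16]{Kol96}. Given finitely many proper
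families of connected one-cycles on $X$, there are a dense open subset
$X^\circ\subset X$ and a proper surjective morphism
$\varphi:X^\circ\to T$ with connected fibers, each of which is a full
equivalence class for chains of these cycles. Moreover, two points of a
fiber are joined by a chain of at most $2^{n-\dim T}-1$ cycles.

We apply this to the closure, in the Chow variety, of the constructible
set of rational $V$-curves of bounded degree. By
Lemma~\ref{lem:specialization}, each cycle in this closure is supported
on a connected union of rational $V$-curves.

\begin{proof}[Proof of Theorem~\ref{thm:connected}]
\proofheading{The quotient.}
Choose the degree bound so that $\dim T$ is minimal. For a larger bound,
the general equivalence class is smooth and connected, contains a general
fiber of $\varphi$, and has the same dimension. The two therefore
coincide. Since there are only countably many bounds, the fiber
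$X_0=\varphi^{-1}(t_0)$ through a very general point $x_0$ contains
every rational $V$-curve that meets it. We take $x_0\notin\Sigma$. Then
$X_0\cap\Sigma=\varnothing$, by Lemma~\ref{lem:restriction}.

If $T$ is a point, properness gives $X^\circ=X$, and any two points are
joined by a chain of rational $V$-curves. Suppose that $\dim T>0$.
Shrink $T$ to an affine neighborhood of $t_0$, and choose a closed
integral curve $B\subset T$ through $t_0$.

\proofheading{Curves over the base.}
Let $\mathcal C$ be the set of maps $f:C\to X$ from smooth connected
projective curves such that $f(C)$ meets $X^\circ$ and $\varphi\circ f$
maps dominantly to $B$. This set is nonempty. For $f\in\mathcal C$, let
$\deg_Bf$ be the degree of $\varphi\circ f$ over $B$, and put
\[
 \alpha=\inf_{f\in\mathcal C}\frac{\deg f^*A}{\deg_Bf}.
\]
We have $\alpha>0$. To see this, take a regular function on $T$ that is
nonconstant on $B$. There is a finite open cover of $X^\circ$ on whose
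members its pullback is a ratio of two forms of degree at most some
$m_0$, with nonvanishing denominator. The induced rational function on
$C$ has degree at least $\deg_Bf$ and at most $m_0\deg f^*A$.

Let $f\in\mathcal C$. The map $f^{-1}(X^\circ)\to B$ is proper and
dominant, so $f(C)$ meets $X_0$. In particular
$f(C)\not\subset\Sigma$, and Lemma~\ref{lem:shortening} gives
$\Phi:S\to X$ and $f'$. The image of some fiber of $S\to\widetilde C$
meets $X_0$, and it is then contained in $X_0$. The nearby fibers thus
map into $X^\circ$. They are contracted by $\varphi$, since $T$ is
affine. So $\varphi\circ f'=\varphi\circ f\circ\rho$ on a dense open
set. It follows that $f'\in\mathcal C$ and
\[
 \frac{\deg f'^*A}{\deg_Bf'}
 \leq(1-\varepsilon)\frac{\deg f^*A}{\deg_Bf}.
\]
This contradicts $\alpha>0$, and proves the first assertion. A smooth
complex projective variety that is rationally chain connected is
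rationally connected~\cite[Theorem~IV.3.10]{Kol96}.

\proofheading{The brackets.}
Let $\mathcal G\subset T_X$ be the coherent subsheaf generated by $V$
and its iterated brackets. The locus where the image of $\mathcal G$ in
$T_xX$ has dimension less than $j$ is defined by the functions
$\theta(\eta_1,\ldots,\eta_j)$, where $\theta$ is a local $j$-form and
$\eta_i\in\mathcal G$. Their ideal is stable under $V$, because
$[V,\mathcal G]\subset\mathcal G$. By Lemma~\ref{lem:restriction} and
chain connectedness, each such locus is empty or equal to $X$. So
$\mathcal G$ is an integrable subbundle. Every $V$-curve lies in a leaf,
hence $X$ is a single leaf, and $\mathcal G=T_X$.
\end{proof}

\section{The order inequality and the volume bound}\label{sec:volume}

From now on $L$ is ample. Letting the jet order tend to infinity in the
two height estimates removes all dependence on the embedding.

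\begin{proposition}[The order inequality]\label{prop:order}
Let $f:C\to X$ be a $V$-curve with $d=\deg f^*L$, and let
$\sigma\in H^0(X,\cN)$. Then, for any $x,y\in f(C)$,
\[
 \nu_x(\sigma)\leq\deg f^*\cN+3nd\,\nu_y(\sigma).
\]
\end{proposition}

\begin{proof}
Let $s$ be the order of $\sigma$ at a general point of $f(C)$. By
semicontinuity $s\leq\nu_y(\sigma)$, and we may assume that $s$ is
finite. Write $x=f(p)$. If $s=0$, then $f^*\sigma\neq0$, and
Lemma~\ref{lem:restriction} gives
$\nu_x(\sigma)\leq\ord_pf^*\sigma\leq\deg f^*\cN$.

Suppose that $s\geq1$. By Lemma~\ref{lem:restriction}, the order
$\tau=\nu_x(\sigma)$ is finite, and we may assume that
$e=\tau-\deg f^*\cN\geq0$. Propositions~\ref{prop:height},
\ref{prop:upper}(ii), and~\ref{prop:lower}, applied to $Y^p$, give
\[
 2nd\,h_{(r+1)k}+(r+1)\delta a
 \geq(d-r-1)h_k+\frac es\bigl(h_{\lfloor k/s\rfloor}-h_{n-1}\bigr)
\]
for every $k\geq sn$. Divide by $\log k$ and let $k\to\infty$. Since
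$d\geq1$ and $r\leq n$, we obtain
\[
 \frac es\leq(2n-1)d+r+1\leq3nd.\qedhere
\]
\end{proof}

To iterate this inequality we need chains of bounded total degree.
Rational $V$-curves can be broken by a dimension count, even though they
cannot always be glued.

\begin{lemma}[Short links]\label{lem:links}
Any two points of a rational $V$-curve are joined by a chain of rational
$V$-curves, each of $L$-degree at most $n+1$.
\end{lemma}

\begin{proof}
\proofheading{Deformations tangent to $V$.}
Let $b:\PP^1\to X$ be the normalization of the curve, and put
$d=\deg b^*L$ and $Q=T_X/V$. The maps tangent to $V$ form a closed
subscheme $\Hom^V\subset\Hom(\PP^1,X)$, defined by the vanishing of the
image of the differential in $Q$. Linearizing this condition at $b$ gives
a complex in degrees $0$ and $1$,
\[
 \mathcal K=\bigl[b^*T_X\xrightarrow{\ \nabla\ }
 \Omega_{\PP^1}\otimes b^*Q\bigr],
\]
where $\nabla$ is a first-order differential operator whose symbol is
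the projection $T_X\to Q$. The tangent space of $\Hom^V$ at $b$ is
$\mathbb H^0(\mathcal K)$.

Given a tangent deformation and a small extension of its base, choose
lifts as maps on an affine cover of $\PP^1$. Their differences and their
failures to be tangent to $V$ form a \v Cech one-cocycle of $\mathcal K$.
Its class vanishes exactly when a global tangent lift exists. So
$\mathbb H^1(\mathcal K)$ is an obstruction space, and
\[
 \dim_{[b]}\Hom^V\geq\chi(\mathcal K)-\dim\mathbb H^2(\mathcal K).
\]
Riemann--Roch gives $\chi(\mathcal K)=d+2n-r$. By Serre duality,
$\mathbb H^2(\mathcal K)$ is dual to the kernel of the adjoint of
$\nabla$ on $H^0(b^*Q^\vee)$. The adjoint has injective symbol. Elements
of its kernel thus satisfy a first-order linear differential system of
rank $n-r$, and are determined by their value at one point. Hence
$\dim\mathbb H^2(\mathcal K)\leq n-r$ and $\dim_{[b]}\Hom^V\geq d+n$.

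\proofheading{Breaking the curve.}
Let the two points be $b(0)\neq b(\infty)$, and suppose that
$d\geq n+2$. The maps in $\Hom^V$ with these two values form a scheme of
dimension at least two at $b$. Choose a curve in it through $b$ that is
not contained in the orbit of $b$ under reparametrization. By Mori's
two-point bend-and-break~\cite[Proposition~3.2 and its proof]{Deb01},
this family degenerates to a connected, reducible or nonreduced cycle of
rational curves through both points. Its components have degree less
than $d$, and they are $V$-curves by Lemma~\ref{lem:specialization}.
Induction on $d$ completes the proof.
\end{proof}

\begin{corollary}[The volume bound]\label{cor:volume}
Put $\Lambda_n=(3n)^{(n+1)2^n}$. Every nonzero
$\sigma\in H^0(X,L^m)$ satisfies $\nu_x(\sigma)\leq m\Lambda_n$ at every
point $x$. Consequently $L^n\leq\Lambda_n^n$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:connected} and Lemma~\ref{lem:links}, the quotient of
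$X$ by rational $V$-curves of $L$-degree at most $n+1$ is a point. The
bound on the number of cycles in the quotient theorem shows that any two
points are joined by a chain of rational $V$-curves of total degree less
than $(n+1)2^n$.

Take such a chain from a point $x_0$ with $\sigma(x_0)\neq0$ to $x_l=x$.
Let its $i$-th link have degree $d_i$ and join $x_{i-1}$ to $x_i$.
Proposition~\ref{prop:order} gives
\[
 \nu_{x_i}(\sigma)+m\leq3nd_i\bigl(\nu_{x_{i-1}}(\sigma)+m\bigr)
 \leq(3n)^{d_i}\bigl(\nu_{x_{i-1}}(\sigma)+m\bigr).
\]
Since $\nu_{x_0}(\sigma)=0$, the first assertion follows. In particular,
$\mult_x\sigma\leq m\Lambda_n$ for every nonzero $\sigma$, so
$h^0(X,L^m)\leq\binom{m\Lambda_n+n}{n}$. Letting $m\to\infty$ gives
$L^n\leq\Lambda_n^n$.
\end{proof}

\section{The boundedness theorem}\label{sec:boundedness}

A bound on $L^n$ does not by itself bound a polarized manifold. We also
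need to control $K_X\cdot L^{n-1}$. The lower height estimate bounds the
slopes of $V$, and the brackets pass this bound on to $T_X$.

\begin{lemma}[The canonical degree]\label{lem:canonical}
One has $-(n+1)L^n\leq K_X\cdot L^{n-1}\leq2n^3L^n$.
\end{lemma}

\begin{proof}
The first inequality holds because $K_X+(n+1)L$ is nef, by Mori's cone
theorem. For the second, all slopes are taken with respect to $L^{n-1}$.

Let $W\subset V$ be a nonzero saturated subsheaf. It is a subbundle near
a general complete-intersection curve $C$ of divisors in a large multiple
of $L$; if $n=1$, take $C=X$. The jets tangent to $W$ define a dominant
subvariety of $Y^0$. Its height is $-\deg(W|_C)h_k$, since the proof of
Proposition~\ref{prop:height} uses the subbundle only near $C$. Applying
Proposition~\ref{prop:lower} and letting $k\to\infty$, we find
\[
 c_1(W)\cdot L^{n-1}\leq2nL^n.
\]
As $c_1(V)\cdot L^{n-1}>0$, it follows that $\mu_{\min}(V)\geq-2nL^n$.

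Put $V_0=0$ and $V_1=V$, and let $V_{j+1}$ be the saturation of
$V_j+[V,V_j]$ in $T_X$. The ranks increase until the sequence
stabilizes, so $V_n=T_X$ by Theorem~\ref{thm:connected}. The bracket
induces generically surjective $\OO_X$-linear maps
\[
 V\otimes(V_j/V_{j-1})\longrightarrow V_{j+1}/V_j.
\]
In characteristic zero the minimal slope is additive on tensor
products~\cite[Theorem~3.1.4]{HL10}. Each nonzero quotient $V_j/V_{j-1}$
therefore has minimal slope at least $-2njL^n\geq-2n^2L^n$. Adding the
degrees of these quotients gives $-K_X\cdot L^{n-1}\geq-2n^3L^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
The inequality is Corollary~\ref{cor:volume}. Together with
Lemma~\ref{lem:canonical}, it leaves finitely many values for the
integers $L^n$ and $K_X\cdot L^{n-1}$. Matsusaka's big theorem, in the
form due to Koll\'ar and Matsusaka~\cite{KM83}, \cite[\S10.2]{Laz04},
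states that $L^m$ is very ample for all $m$ beyond a bound depending only
on $n$ and these two integers. We may thus take $A=L^m$, with $m$
depending only on $n$. The complete linear system embeds $X$ in $\PP^N$
with $N\leq A^n+n-1$.

At each $x\in X$, the subspace $V_x$ is the tangent space of a unique
$r$-plane of $\PP^N$ through $x$. Recording the point and the plane gives
an embedding
\[
 X\hookrightarrow\PP^N\times\operatorname{Gr}(r+1,N+1),
\]
whose image determines $(X,V)$. The tautological subbundle pulls back to
an extension of $V\otimes A^{-1}$ by $A^{-1}$, so the Pl\"ucker class
restricts to $(r+1)A-L$. The image consequently has degree
$((r+2)m-1)^nL^n$, which is bounded in terms of $n$.

Smooth subvarieties of bounded degree lie in finitely many components
of the Hilbert scheme. Among them, consider those that embed in $\PP^N$
and for which each plane contains its point and lies in the embedded
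tangent space there. These conditions are locally closed. The resulting
universal family is smooth and projective, and the planes define a
subbundle of its relative tangent bundle. The disjoint union over the
finitely many values of $r$ and $N$ is the required family.
\end{proof}

\end{document}
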